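# Finiteness of Automorphism Groups of Manifolds with Infinite Fundamental Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold of dimension $d\ge5$ whose fundamental group $\pi$ is of finite type and whose higher homotopy groups are finitely generated in degrees at most $d/2+1$. We prove that the group of pseudoisotopy classes of diffeomorphisms inducing the identity on $\pi$ is of finite type if and only if the Wall group $L^s_{d+2}(\mathbb Z\pi,w)$ is finitely generated. Its image in the group of self-equivalences is always of finite type. This extends finiteness theorems of Sullivan and Bustamante–Krannich–Kupers to infinite fundamental groups, without assuming the Novikov or Farrell–Jones conjectures. The proof uses a vanishing theorem for symmetric signatures of mapping tori. We also extend Goldman's results on simple self-equivalences beyond nilpotent spaces.

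## Introduction

Sullivan [Su] proved that the mapping class group of a simply connected closed manifold of dimension at least $6$ is commensurable up to finite kernel with an arithmetic group. It is therefore of *finite type*: it has a classifying space with finitely many cells in each dimension. Bustamante–Krannich–Kupers [BKK], completing work of Triantafillou, extended this finiteness to finite fundamental groups. For infinite fundamental groups it fails already for tori [HS], but the diffeomorphisms responsible are pseudoisotopic to the identity. This leaves the question of finiteness for pseudoisotopy classes.

Throughout, $M$ is a closed connected based smooth manifold of dimension $d\geq5$, with fundamental group $\pi$ and orientation character $w$. Write $\mathcal D(M)$ for the group of based diffeomorphisms inducing the identity on $\pi$, up to based pseudoisotopy.

**Theorem A.** *Suppose that $\pi$ is of finite type and that $\pi_n(M)$ is a finitely generated abelian group for $2\le n\le d/2+1$.*

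1. *The image of $\mathcal D(M)$ in $\pi_0\mathrm{hAut}_*(M)$ is of finite type.*
2. *The following are equivalent: $\mathcal D(M)$ is of finite type; $\mathcal D(M)$ is finitely generated; $L^s_{d+2}(\mathbb Z\pi,w)$ is finitely generated.*

The hypotheses hold whenever the universal cover has finitely generated homology. This includes nilpotent manifolds, manifolds of nonnegative Ricci curvature, and bundles with simply connected fibre over aspherical manifolds. They also hold for connected sums of aspherical manifolds and for boundaries of high-dimensional thickenings of finite aspherical complexes, so every group with a finite classifying space occurs. Neither the hypothesis on homotopy groups nor the restriction to the identity on $\pi$ can be dropped (Examples 2.9 and 2.10).

Goldman [Go, §2.3] asks whether $\mathcal D(M)$ is commensurable to an arithmetic group when $M$ is nilpotent, and points to infinitely generated $L$-groups as a possible obstacle. We do not prove arithmeticity, but we obtain its main consequence: $\mathcal D(M)$ is of finite type for every nilpotent $M$ (Corollary 2.7).

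For a general $\pi$ almost nothing is known about $L_{d+1}(\mathbb Z\pi,w)$, which obstructs deforming a self-equivalence to a diffeomorphism. We nevertheless compute this obstruction rationally. Call a self-equivalence inducing the identity on $\pi$ *algebraic* if its action on $H_*(\widetilde M;\mathbb Q)$ is annihilated by a nonzero rational polynomial. The next theorem has no hypothesis on the homotopy groups of $M$.

**Theorem B.** *Let $f$ be an algebraic self-equivalence of $M$. Some positive power of $f$ is homotopic to a diffeomorphism if and only if some positive power $g$ of $f$ is simple, preserves the fundamental class and the rational Pontryagin classes, and satisfies $\bar A\eta(g)=0$.*

Here $\eta(g)$ records the higher signatures of the mapping torus, and $\bar A$ is induced by the assembly map (§2.2). The last condition is automatic if $H_*(M;\mathbb Q^w)\to H_*(\pi;\mathbb Q^w)$ is onto. Theorem B rests on Theorem 2.1, an $L$-theoretic counterpart of Goldman's vanishing theorem for Whitehead torsion.

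The treatment of Whitehead torsion applies to complexes as well.

**Theorem C.** *Let $X$ be a connected based finite complex with finitely generated higher homotopy groups. The group $\pi_0\mathrm{hAut}^s_{*,\pi_1}(X)$ of simple self-equivalences inducing the identity on $\pi_1(X)$ is of finite type. If $\pi_1(X)$ has a cocompact classifying space for proper actions, this group is commensurable up to finite kernel with an arithmetic group.*

This was known for finite fundamental groups [BKK, Theorem 2.2] and for nilpotent spaces [Go, Theorem C].

Theorems A and C both go through the ring $\Lambda$ of chain homotopy classes of endomorphisms of $C_*(\widetilde X)$. We show that $\Lambda$ is finitely generated as an abelian group and that the self-equivalences have arithmetic image in its units. For manifolds, Poincaré duality makes up for the infinitely generated homotopy groups above the middle dimension. The torsion and the rational surgery obstructions are then controlled by $\Lambda$. The necessary extension of Sullivan's arithmeticity theorem is proved in the appendix. All arguments apply equally to PL and topological manifolds.

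## 1. Homotopy Theory

### 1.1. Preliminaries

Algebraic groups are linear and defined over $\mathbb Q$. We discard components without rational points and identify a group with its rational points. An algebraic representation is a union of finite-dimensional ones. A homomorphism to an algebraic group has *arithmetic image* if its image is an arithmetic subgroup of some algebraic subgroup, or equivalently of its Zariski closure.

**Fact 1.1** (see [Se], [DDK], [BKK, §1]).

1. *Arithmetic groups and virtually polycyclic groups are of finite type. Solvable subgroups of arithmetic groups are polycyclic.*
2. *Finite type passes to and from subgroups of finite index. If $N$ is a normal subgroup of finite type in $G$, then $G$ is of finite type if and only if $G/N$ is.*
3. *Having arithmetic image is preserved by composing with an algebraic homomorphism, and by restricting to the preimage of an algebraic subgroup.*
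4. *A connected space with finitely generated higher homotopy groups has a CW model with finite skeleta if and only if its fundamental group is of finite type.*

We consider $\pi$-spaces up to equivariant maps that are weak equivalences, and take all actions to be free. Put $H^*_\pi(Q;P)=H^*(Q/\pi;P)$. Write $\mathrm{hAut}^\pi(Q)$ for the space of equivariant self-equivalences and $\mathcal E(Q)$ for its group of components. If $\pi=\pi_1(X)$, evaluation at a point of the simply connected space $\widetilde X$ shows that
$$\mathcal E(\widetilde X)=\pi_0\mathrm{hAut}_{*,\pi_1}(X).$$

Write $C(Q)$ for the chain complex and $[K,D]$ for morphisms in the derived category of $\mathbb Z\pi$. A complex $D$ is *small* if $\bigoplus_n H_n(D)$ is a finitely generated abelian group. A $\pi$-space $Q$ is *small* if it is simply connected and $\bigoplus_n\pi_n(Q)$ is a finitely generated abelian group.

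**Theorem 1.2** (proved in the appendix). *Let $\pi$ be of finite type and let $Q$ be a small $\pi$-space. There is a homomorphism with finite kernel from $\mathcal E(Q)$ onto an arithmetic subgroup of an algebraic group $G_Q$. Moreover:*

1. *For every small complex $D$, the action on $[C(Q),D]\otimes\mathbb Q$ extends to an algebraic representation of $G_Q$.*
2. *A subgroup of $\mathcal E(Q)$ whose elements act unipotently on $\pi_*(Q)\otimes\mathbb Q$ is virtually polycyclic.*

To apply (2), recall that a map which is the identity on $H_{\le n}(Q;\mathbb Q)$ is unipotent on $\pi_{\le n}(Q)\otimes\mathbb Q$, by induction up the minimal model.

### 1.2. The Endomorphism Ring

For a connected finite complex $X$ with fundamental group $\pi$, put
$$C=C(\widetilde X),\qquad \Lambda=[C,C],\qquad \Lambda_{\mathbb Q}=\Lambda\otimes\mathbb Q,\qquad \Gamma=\mathcal E(\widetilde X).$$
Let $\rho\colon\Gamma\to\Lambda_{\mathbb Q}^\times$ be the action on chains.

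**Definition 1.3.** The complex $X$ is *tame* if $\Lambda$ is finitely generated as an abelian group, and $\rho$ has virtually polycyclic kernel and arithmetic image.

If $X$ is tame then every element of $\Gamma$ is algebraic, since $\Lambda_{\mathbb Q}$ is finite-dimensional.

**Proposition 1.4.** *If the higher homotopy groups of $X$ are finitely generated, then $X$ is tame. Moreover, $\rho$ factors as a homomorphism $\Gamma\to G$ with finite kernel and arithmetic image, followed by an algebraic homomorphism.*

*Proof.* The group $\pi$ is of finite type by Fact 1.1(4), and $C$ is small. Let $Q=\tau_{\le n}\widetilde X$ with $n>\dim X$. Obstruction theory gives $\Gamma=\mathcal E(Q)$ and $\Lambda=[C(Q),C]$. The latter is finitely generated because $C$ is both finite free and small.

Let $G$ be the Zariski closure of the image of $\Gamma$ in $G_Q$. By Theorem 1.2(1), the action of $\Gamma$ on $\Lambda_{\mathbb Q}$ by right multiplication extends to $G$. Right multiplications by units form a closed subgroup of $\mathrm{GL}(\Lambda_{\mathbb Q})$, so we obtain the factorization. The kernel of $\rho$ acts trivially on $H_*(\widetilde X;\mathbb Q)$ and is virtually polycyclic by Theorem 1.2(2). ∎

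### 1.3. Poincaré Duality

In this subsection $M$ satisfies the hypotheses of Theorem A. Put $q=\lfloor d/2\rfloor+1$, so that $2q\geq d+1$. We first detect $\Lambda$ by a small complex.

**Lemma 1.5.** *There are a small complex $D$ and a map $\phi\colon C\to D$ such that $\phi_*\colon\Lambda\to[C,D]$ is injective. In particular $\Lambda$ is a finitely generated abelian group.*

*Proof.* Write $K\otimes_\pi K'$ for the derived coinvariants of $K\otimes^L K'\otimes\mathbb Z^w$. Duality gives $[C,K]\cong H_d(C\otimes_\pi K)$, naturally in $K$.

Let $C_\le=\tau_{\le q}C$, which is small, and $C_>=\tau_{>q}C$. The complex $C_>\otimes_\pi C_>$ has no homology below degree $2q+2$. Hence
$$[C,C_>]=H_d(C\otimes_\pi C_>)\longrightarrow V:=H_d(C_\le\otimes_\pi C_>)$$
is injective. Both $C_\le\otimes_\pi C$ and $C_\le\otimes_\pi C_\le$ have finitely generated homology in each degree, the latter because $\pi$ is of finite type. So $V$ is finitely generated.

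Complexes of abelian groups split, so there is a map $C_\le\otimes_\pi C_>\to V[d]$ inducing the identity on $H_d$. Its adjoint is a map to a small complex,
$$\psi\colon C_>\to D'=\mathrm{RHom}_{\mathbb Z}(C_\le\otimes\mathbb Z^w,V[d]).$$
The injection above factors through $\psi_*\colon[C,C_>]\to[C,D']$, which is therefore injective.

Let $D$ be the homotopy pushout of $C\leftarrow C_>\to D'$. There is a map from the triangle $C_>\to C\to C_\le$ to the triangle $D'\to D\to C_\le$. Thus $D$ is small, and the four lemma shows that $[C,C]\to[C,D]$ is injective. ∎

Next we describe maps into $M$ over a highly connected quotient. Let $R=\tau_{\le q}\mathbb S$. The H-space $B\mathrm{GL}_1(R)$ has finite homotopy groups, almost all zero. It classifies local systems of $R$-modules with fibre $\Sigma^{-d}R$. For such a system $\nu$ on a space $B$ and a map $E\to B$, write $E^\nu$ for the Thom spectrum, the colimit of the pullback of $\nu$.

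The Spivak fibration gives such a system $\nu_M$ on $M$, preserved up to equivalence by self-equivalences. Duality [Kl] gives an equivalence
$$\lim\nolimits_M\mathcal L\simeq\operatorname{colim}_M(\mathcal L\otimes_R\nu_M),$$
natural in local systems $\mathcal L$ of $R$-modules. For $\mathcal L=R$ it takes $1$ to the fundamental class.

The following is a spherical variant of a theorem of Hambleton–Sözer [HSö, Theorem A]. We prove it by fibrewise stabilization, as in Klein–Williams [KW].

**Lemma 1.6.** *Let $M'$ be a second copy of $M$. Let $c\colon M\to B$ and $c'\colon M'\to B$ be $(q+1)$-connected, and fix an equivalence $c'^*\nu\simeq\nu_{M'}$. Let $\Phi$ be the fibre of $\Omega^\infty M^\nu\to\Omega^\infty B^\nu$ over $c'_*[M']$. Then*
$$\mathrm{Map}_B(M',M)\to\Phi,\qquad f\mapsto f_*[M'],$$
*is $2$-connected.*

*Proof.* The source is the space of sections of $E=M'\times_BM\to M'$, whose fibres $F$ are $q$-connected. By Freudenthal's theorem, $F$ maps by a $(2q+1)$-connected map to the fibre of $\Omega^\infty(R\otimes F_+)\to\Omega^\infty R$ over $1$. Take sections and apply duality. This gives a $(2q+1-d)$-connected map from $\mathrm{Map}_B(M',M)$ to the fibre of $\Omega^\infty E^\nu\to\Omega^\infty M'^\nu$ over $[M']$.

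To compare that fibre with $\Phi$, consider the square formed by $E^\nu$, $M^\nu$, $M'^\nu$ and $B^\nu$. Its total fibre is $\operatorname{colim}_B(\nu\otimes\bar F\otimes\bar F')$. Here $\bar F$ is the fibre of $\Sigma^\infty_+F\to\mathbb S$, and $\bar F'$ is defined likewise from $c'$. Both are $(q+1)$-connective, so the total fibre is $(2q+2-d)$-connective. Since $2q+1-d\ge2$, the lemma follows. ∎

**Theorem 1.7.** *The manifold $M$ is tame, and $\pi_1\mathrm{hAut}^\pi(\widetilde M)$ is finitely generated.*

*Proof.* *Step 1: a small approximation.* Take $D$ from Lemma 1.5. Let $e>0$ annihilate the torsion of $[C,D]$, and choose a basis $\phi_1,\dots,\phi_r$ of the lattice $e[C,D]$. Each $f\in\Gamma$ acts on this lattice by a matrix $a(f)\in\mathrm{GL}_r(\mathbb Z)$. The $\phi_i$ and $\nu_M$ define an equivariant map
$$t\colon\widetilde M\to Y=\Omega^\infty(D^r)\times B\mathrm{GL}_1(R),\qquad\text{with }\ tf\simeq(a(f)\times1)t.$$

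Take the Moore–Postnikov factorization $\widetilde M\xrightarrow{c}Q\to Y$ in which $c$ is $(q+1)$-connected and the second map is injective on $\pi_{q+1}$ and bijective above. Then $Q$ is small. The space $B=Q/\pi$ has finite skeleta and carries a system $\nu$ with $c^*\nu\simeq\nu_M$. The groups $\pi_j(B^\nu)$ are finitely generated, with rationalizations $H_{d+j}(B;\mathbb Q^w)$.

Let $\widehat\Gamma$ be the group of homotopy classes of automorphisms of the arrow $c$. Its elements are pairs $(f,g)$ of equivariant self-equivalences with a homotopy $cf\simeq gc$. Since the factorization is functorial, every $f\in\Gamma$ lifts to such a pair with $g$ covering $a(f)\times1$.

*Step 2: the kernel of $\widehat\Gamma\to\mathcal E(Q)$ is virtually polycyclic.* It is a quotient of the group $J$ of homotopy classes of self-equivalences of $M$ over $B$. Apply Lemma 1.6 with $c'=c$. The set $\pi_0\Phi$ is a torsor under the finitely generated abelian group $\Pi=\pi_1(B^\nu,M^\nu)$, and $J$ acts on it by affine maps. By the lemma the orbit map at $[M]$ is injective, so the action is faithful.

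In $\Pi\otimes\mathbb Q=H_{d+1}(B,M;\mathbb Q^w)$, the group $J$ fixes the image of $H_{d+1}(B;\mathbb Q^w)$ pointwise. This image has codimension at most one. So the image of $J$ in $\mathrm{GL}(\Pi/\mathrm{tors})$ is solvable, hence polycyclic. The affine maps acting trivially on $\Pi/\mathrm{tors}$ contain the translations with finite index. Thus $J$ is virtually polycyclic.

*Step 3: $\widehat\Gamma\to G_Q$ has arithmetic image.* Let $\Delta\le\mathcal E(Q)$ be the stabilizer of $\{\pm c_*[M]\}\subset H_d(B;\mathbb Q^w)$. It has arithmetic image by Theorem 1.2(1), applied to $\mathbb Z^w[d]$. It contains the image of $\widehat\Gamma$, and we show that the index is finite.

Consider the group of pairs $(g,\beta)$ with $g\in\Delta$ and $\beta\colon\nu\simeq g^*\nu$. Its image in $\Delta$ has finite index because $[B,B\mathrm{GL}_1(R)]$ is finite. It acts on the finitely generated group $\pi_0(B^\nu)$ and fixes $c_*[M]$ up to sign and torsion. So a subgroup of finite index fixes $c_*[M]$ exactly.

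For $(g,\beta)$ in this subgroup, apply Lemma 1.6 with $c'=gc$. There is a point of $\Phi$ over $[M]$, and hence a map $f\colon M\to M$ of degree $\pm1$ with $cf\simeq gc$. It is an isomorphism on $\pi$ and on $H_{\le q}(\widetilde M)$. Its kernel complex satisfies $d$-dimensional duality [Wa2, Lemma 2.2], so the kernel homology also vanishes in degrees at least $d-q$. Thus $f$ is an equivalence and $g$ comes from $\widehat\Gamma$.

*Step 4: conclusion.* The $\widehat\Gamma$-equivariant map $[C(Q),D]\otimes\mathbb Q\to[C,D]\otimes\mathbb Q$ is onto, since each $\phi_i$ extends over $Q$. Its target is therefore an algebraic representation of the Zariski closure of the image of $\widehat\Gamma$ in $G_Q$. By Step 3, $\Gamma$ has arithmetic image in $\mathrm{GL}([C,D]\otimes\mathbb Q)$. By Lemma 1.5 this is a faithful $\Lambda_{\mathbb Q}$-module, so $\rho$ has arithmetic image.

If $\rho(f)=1$ then $a(f)=1$, so $f$ has a lift $(f,g)$ with $g$ acting trivially on $\pi_{>q}(Q)$. Such a $g$ also acts trivially on $H_{\le q}(Q;\mathbb Q)$, hence unipotently on $\pi_*(Q)\otimes\mathbb Q$. The group of all such lifts is virtually polycyclic by Theorem 1.2(2) and Step 2. It surjects onto $\ker\rho$, so $M$ is tame.

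Finally, consider the fibre sequence
$$\mathrm{Map}_B(M,M)\to\mathrm{Map}^\pi(\widetilde M,\widetilde M)\to\mathrm{Map}^\pi(\widetilde M,Q).$$
The fundamental group of the fibre is $\pi_2(B^\nu,M^\nu)$ by Lemma 1.6. That of the base is polycyclic, by induction over the cells of $M$. This proves the last assertion. ∎

### 1.4. Whitehead Torsion

Gersten [Ge] assigns an element of $K_1$ to every chain self-equivalence of a finitely dominated projective complex. It is homotopy invariant, and additive for compositions and for short exact sequences. Applied to the complexes $C^{\oplus m}$, it gives a homomorphism $K_1(\Lambda)\to K_1(\mathbb Z\pi)$. The Whitehead torsion is the composite
$$\tau\colon\Gamma\to K_1(\Lambda)\to K_1(\mathbb Z\pi)\to\mathrm{Wh}(\pi).$$

**Proposition 1.8.** *Let $X$ be tame and let $\mathbf H\le\Lambda_{\mathbb Q}^\times$ be an algebraic subgroup. Then $\rho^{-1}(\mathbf H)\cap\ker\tau$ is of finite type.*

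*Proof.* Replace $\mathbf H$ by the identity component of the Zariski closure of $\rho(\Gamma)\cap\mathbf H$. This changes the group in question by finite index, and now $\rho(\Gamma)\cap\mathbf H$ is an arithmetic subgroup of $\mathbf H$. Let $\mathbf R$ be the solvable radical of $\mathbf H$ and let $\mathbf S$ be a semisimple Levi subgroup. We claim that $\tau$ has finite image on the finitely generated group $\Gamma_{\mathbf S}=\rho^{-1}(\mathbf S)$.

Choose a semisimple subalgebra $\Sigma\subset\Lambda_{\mathbb Q}$ complementary to the radical. Then $\Sigma^\times$ is a maximal reductive subgroup of $\Lambda_{\mathbb Q}^\times$. After conjugating $\Sigma$ we may assume that $\mathbf S\le\Sigma^\times$ [Mo]. Let $\Lambda'\subset\Lambda$ be the preimage of $\Sigma$, and let $\mathfrak t$ be its finite torsion ideal. On $\Gamma_{\mathbf S}$, the map $\tau$ factors through $K_1(\Lambda')$.

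The reduced norm of $\Sigma$ is trivial on $\mathbf S$. The ring $\Lambda'/\mathfrak t$ is an order in $\Sigma$, so the reduced norm has finite kernel on $K_1(\Lambda'/\mathfrak t)$ [Ol, Chapter 2]. The kernel of $K_1(\Lambda')\to K_1(\Lambda'/\mathfrak t)$ is torsion, since it comes from the finite groups of invertible matrices congruent to $1$ modulo $\mathfrak t$. This proves the claim.

The map $\mathbf S\to\mathbf H/\mathbf R$ is an isogeny. By the claim, $\Gamma_{\mathbf S}\cap\ker\tau$ maps onto an arithmetic subgroup of $\mathbf H/\mathbf R$. So does $\rho^{-1}(\mathbf H)$, and hence so does the intermediate group $\rho^{-1}(\mathbf H)\cap\ker\tau$. The kernel lies in $\rho^{-1}(\mathbf R)$, which is virtually polycyclic. Now apply Fact 1.1. ∎

## 2. Main Results

### 2.1. Vanishing Theorem

In §2.1 and §2.2 we make no assumption on the homotopy groups of $M$.

A finite $m$-dimensional Poincaré complex with a map to $B\pi$ and a $w$-twisted fundamental class has a symmetric signature $\sigma^*\in L^m(\mathbb Q\pi,w)$. This is a Poincaré bordism invariant, depending only on the symmetric chain complex of the induced $\pi$-cover [Ra1].

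For $f\in\Gamma$, let $T_f$ be the quotient by $\pi$ of the mapping torus of $f\colon\widetilde M\to\widetilde M$. It comes with a map $u\colon T_f\to B\pi$. If $f$ has degree one, then $T_f$ has a $w$-twisted fundamental class with Wang boundary $[M]$.

**Theorem 2.1.** *If $f\in\Gamma$ is algebraic and of degree one, then $\sigma^*(T_f)\in L^{d+1}(\mathbb Q\pi,w)$ has finite order.*

*Proof.* We compute $\sigma^*(T_{f^n})$ in two ways. Remove $n+1$ open discs from $S^2$. The resulting surface has a map to $S^1$ of degree $1$ on $n$ boundary circles and of degree $-n$ on the last. Replace $T_f\to S^1$ by a fibration and pull it back to this surface. We obtain a Poincaré bordism over $B\pi$, so
$$\sigma^*(T_{f^n})=n\,\sigma^*(T_f).$$

Now take $n=p^2$, where $p$ is a prime so large that $1+t+\dots+t^{n-1}$ is coprime to a polynomial annihilating $f$ on $H_*(\widetilde M;\mathbb Q)$. The cyclic covering $T_{f^n}\to T_f$ induces a map between the Wang sequences of the $\pi$-covers. On the two copies of $H_*(\widetilde M;\mathbb Q)$ it is given by $1$ and by $1+f+\dots+f^{n-1}$. Both are invertible, so the covering is a chain equivalence over $\mathbb Q\pi$.

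The covering multiplies the fundamental class by $p^2$. So if $(K,\varphi)$ is the symmetric complex of $T_f$, that of $T_{f^n}$ is equivalent to $(K,p^2\varphi)$. Multiplication by $p$ is an isomorphism $(K,\varphi)\cong(K,p^2\varphi)$. Hence $\sigma^*(T_{f^n})=\sigma^*(T_f)$, and therefore $(p^2-1)\sigma^*(T_f)=0$. ∎

### 2.2. Realization Theorem

In this subsection homology has coefficients in $\mathbb Q^w$. For a closed manifold $N$, let $\ell(N)=L(N)\cap[N]$ be the dual of its Hirzebruch class. Put $\ell=\ell(M)$.

Change of decoration, symmetrization and extension of scalars give an isomorphism [Ra1], [Ra2, p. 376]
$$\mathbb L:=L^s_{d+1}(\mathbb Z\pi,w)\otimes\mathbb Q\cong L^{d+1}(\mathbb Q\pi,w)\otimes\mathbb Q.$$
The rational assembly map $A\colon\bigoplus_{i\ge0}H_{d+1-4i}(\pi)\to\mathbb L$ satisfies $\sigma^*(N)=A(u_*\ell(N))$ for closed $(d+1)$-manifolds $u\colon N\to B\pi$ with a $w$-twisted fundamental class [Ra3]. The Novikov conjecture predicts that $A$ is injective, but we will not need this. Put
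$$\mathcal H=\bigoplus_{i\ge0}\operatorname{coker}\big(H_{d+1-4i}(M)\to H_{d+1-4i}(\pi)\big).$$

Let $C_+$ be the fibre of the augmentation $C\otimes\mathbb Q\to\mathbb Q$. If $x\in\Lambda_{\mathbb Q}$ preserves the augmentation, then $x-1$ lifts to a map $C\to C_+$. The lift is unique because $[C,\mathbb Q[-1]]=0$. It induces maps
$$v_x\colon H_k(M)\to H_{k+1}(B\pi,M),\qquad\text{with }\ \partial v_x=x-1\ \text{ and }\ v_{xy}=v_x\circ y+v_y.$$
They depend linearly on $x-1$.

**Definition 2.2.** If $x$ also fixes $\ell$, put $\eta(x)=v_x(\ell)\in\ker\partial=\mathcal H$.

Thus $\eta(xy)=\eta(x)+\eta(y)$. If $f\in\Gamma$ fixes $\ell$, then $\eta(f)$ is represented by $u_*z$ for any $z\in\bigoplus_iH_{d+1-4i}(T_f)$ with Wang boundary $\ell$. Indeed, the lift of $f-1$ gives a map from the triangle $C\xrightarrow{f-1}C\to\operatorname{cone}(f-1)$ to the triangle $C_+\to C\otimes\mathbb Q\to\mathbb Q$. Its third component is the augmentation, which induces $u_*$.

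We use the surgery exact sequence [Wa2, Chapter 10]. Let $\Gamma^\ell\le\Gamma$ be the stabilizer of $\ell$. It acts by composition on the set $[M,G/O]$ of normal bordism classes of degree one normal maps. The function $(g\colon N\to M)\mapsto g_*\ell(N)$ is equivariant. It is finite-to-one, because it determines the $L$-class of an element of the finitely generated group $[M,G/O]$, and this class detects all elements of infinite order. So the subgroup $\Gamma^\nu$ of elements normally bordant to the identity has finite index in $\Gamma^\ell$.

Let $I\le L^s_{d+1}(\mathbb Z\pi,w)$ be the group of surgery obstructions of normal maps to $M\times[0,1]$ relative to the boundary. It is the stabilizer of $[\mathrm{id}]$ in the simple structure set. The surgery obstruction of a normal bordism from the identity to $f$ defines a map
$$\theta\colon\Gamma^\nu\cap\ker\tau\to L^s_{d+1}(\mathbb Z\pi,w)/I,\qquad\text{with }\ [f]=\theta(f)\cdot[\mathrm{id}].$$
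Thus $\theta(f)=0$ exactly when $f$ is homotopic to a diffeomorphism. Composition with a simple equivariant map of degree one preserves surgery obstructions, so stacking bordisms shows that $\theta$ is a homomorphism.

**Proposition 2.3.** *The subspace $I\otimes\mathbb Q\subset\mathbb L$ is the image of $\bigoplus_iH_{d+1-4i}(M)$ under $A$. Hence $A$ induces a map $\bar A\colon\mathcal H\to\mathbb L/(I\otimes\mathbb Q)$, which is injective if $A$ is. If $f\in\Gamma^\nu$ is simple and algebraic, then $\theta(f)\otimes1=\pm\bar A\eta(f)$.*

*Proof.* Let $F\colon W\to M\times[0,1]$ be a normal bordism from the identity to $f$. Join the two ends of $W$ by a cylinder on $M$, and join the two ends of the target by the mapping cylinder of $f$. This gives a map $\widehat F\colon\widehat W\to T_f$ from a closed manifold, which we orient so that $\widehat F$ has degree one.

The map is an equivalence on the added pieces, so $F$ and $\widehat F$ have the same kernel complex over $\mathbb Z\pi$. The symmetrization of a surgery obstruction is the class of the symmetric kernel, which is the difference of the symmetric signatures [Ra1]. By Theorem 2.1, we obtain in $\mathbb L$
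$$\pm\sigma(F)=\sigma^*(\widehat W)-\sigma^*(T_f)=A\big(u_*\widehat F_*\ell(\widehat W)\big).\tag{1}$$

First take $f=\mathrm{id}$. Then $u$ factors through the projection $M\times S^1\to M$. We have
$$\widehat F_*\ell(\widehat W)=(1+y\times s)L(M)\cap[M\times S^1],$$
where $s$ generates $H^1(S^1)$. As $F$ varies over $[\Sigma M_+,G/O]$, the classes $y$ span $\bigoplus_{i>0}H^{4i-1}(M;\mathbb Q)$. The projections to $M$ are the classes $\pm yL(M)\cap[M]$. These span $\bigoplus_iH_{d+1-4i}(M)$ because $L(M)$ is a unit. This proves the first assertion.

For general $f$, the submanifold $M\subset\widehat W$ has trivial normal bundle. So $\widehat F_*\ell(\widehat W)$ has Wang boundary $\ell$, and the right side of (1) represents $\bar A\eta(f)$. ∎

**Theorem 2.4** (Theorem B). *An algebraic $f\in\Gamma$ has a positive power homotopic to a diffeomorphism if and only if it has a positive power $g\in\Gamma^\ell\cap\ker\tau$ with $\bar A\eta(g)=0$.*

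*Proof.* Powers of $f$ are algebraic. If one is homotopic to a diffeomorphism, then its square $g$ lies in $\Gamma^\nu\cap\ker\tau$ and satisfies $\theta(g)=0$. So $\bar A\eta(g)=0$ by Proposition 2.3.

Conversely, a further power of a given $g$ lies in $\Gamma^\nu$. Its image under the homomorphism $\theta$ has finite order by Proposition 2.3, so another power lies in $\ker\theta$. ∎

### 2.3. Finiteness Theorem

**Theorem 2.5** (Theorem A). *Let $M$ satisfy the hypotheses of Theorem A. The image $\mathcal R$ of $\mathcal D(M)$ in $\Gamma$ is of finite type. The group $\mathcal D(M)$ is of finite type if $L^s_{d+2}(\mathbb Z\pi,w)$ is finitely generated, and is not finitely generated otherwise.*

*Proof.* By Theorem 1.7, $M$ is tame, so every element of $\Gamma$ is algebraic. Let $\mathbf H\le\Lambda_{\mathbb Q}^\times$ consist of the elements $x$ that preserve the augmentation, fix $\ell$, and satisfy $\bar A\eta(x)=0$. This subgroup is defined by affine-linear equations, so it is algebraic. By Proposition 1.8 the group
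$$\Gamma'=\rho^{-1}(\mathbf H)\cap\ker\tau\cap\Gamma^\nu$$
is of finite type, since intersecting with $\Gamma^\nu$ only passes to a subgroup of finite index.

By Proposition 2.3, $\theta(\Gamma')$ is a finitely generated abelian torsion group, so it is finite. The same proposition shows that the kernel of $\theta$ on $\Gamma'$ is exactly the group of degree one elements of $\mathcal R$. Hence $\mathcal R$ is commensurable with $\Gamma'$ and is of finite type.

Homotopic arcs in $M\times[0,1]$ are isotopic. Hence $\mathcal D(M)$ is also the group of equivariant diffeomorphisms of $\widetilde M$ up to equivariant pseudoisotopy. Let $\mathcal S$ be the simple structure group of $M\times[0,1]$ relative to the boundary. The $s$-cobordism theorem and surgery give exact sequences of groups [Wa2, Chapters 10 and 17A]
$$\pi_1\mathrm{hAut}^\pi(\widetilde M)\to\mathcal S\to\mathcal D(M)\to\mathcal R\to1,$$
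$$[\Sigma^2M_+,G/O]\to L^s_{d+2}(\mathbb Z\pi,w)\to\mathcal S\to[\Sigma M_+,G/O].$$

Let $Z$ be the image of $L^s_{d+2}(\mathbb Z\pi,w)$ in $\mathcal D(M)$. By naturality of the second sequence, an equivariant diffeomorphism conjugates $Z$ by its degree $\pm1$. In particular $Z$ is normal. The quotient $\mathcal D(M)/Z$ is an extension of $\mathcal R$ by a finitely generated abelian group, so it is of finite type. The kernel of $L^s_{d+2}(\mathbb Z\pi,w)\to Z$ is finitely generated, by the last assertion of Theorem 1.7.

If the $L$-group is finitely generated, then so is $Z$, and $\mathcal D(M)$ is of finite type. Conversely, suppose that $\mathcal D(M)$ is finitely generated. Since $\mathcal D(M)/Z$ is finitely presented, $Z$ is normally generated by finitely many elements. Conjugation acts by signs, so these elements generate $Z$. Hence the $L$-group is finitely generated. ∎

The Whitehead group of a nilpotent group is often infinitely generated. Its $L$-groups are not.

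**Proposition 2.6.** *If $\pi$ is a finitely generated nilpotent group, then $L^s_n(\mathbb Z\pi,w)$ is finitely generated for all $n$ and $w$.*

*Proof.* Let $T$ be the torsion subgroup. The universal cover of the nilmanifold with fundamental group $\pi/T$ is a cocompact classifying space $\underline E\pi$ for proper actions. The Farrell–Jones conjectures with coefficients hold for $\pi$ [BFL]. No subgroup of $\pi$ maps onto the infinite dihedral group, so in $L^{\langle-\infty\rangle}$-theory it suffices to use finite subgroups [Lü, Lemma 4.2]. Their $L$-groups are finitely generated, hence so are the groups $L^{\langle-\infty\rangle}_n(\mathbb Z\pi,w)$.

For $j\le1$ the group $H^\pi_j(\underline E\pi;\mathbf K_{\mathbb Z})$ is finitely generated and injects into $K_j(\mathbb Z\pi)$. Lück–Steimle [LS, Theorems 0.1 and 0.2] show that the cokernel is an induced $\mathbb Z/2$-module, provided one can choose generators of the infinite cyclic quotients of virtually cyclic subgroups with signs compatible under inclusion and conjugation. A bi-invariant order on $\pi/T$ supplies such a choice.

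It follows that $\mathrm{Wh}(\pi)$, $\widetilde K_0(\mathbb Z\pi)$ and $K_{-1}(\mathbb Z\pi)$ have finite Tate cohomology. The lower $K$-groups vanish, because they do for virtually cyclic groups [FJ]. The Rothenberg sequences finish the proof. ∎

**Corollary 2.7.** *Let $M$ satisfy the hypotheses of Theorem A. Suppose that $\pi$ is nilpotent, or that $B\pi$ is finite and $\pi$ satisfies the Farrell–Jones conjectures. Then $\mathcal D(M)$ is of finite type. So is the group of unbased pseudoisotopy classes with trivial image in $\mathrm{Out}(\pi)$, and, if $\mathrm{Out}(\pi)$ is finite, the group of all pseudoisotopy classes.*

This applies to every nilpotent manifold of dimension at least $5$, since finite nilpotent complexes have finitely generated homotopy groups.

*Proof.* The $L$-groups are finitely generated: in the first case by Proposition 2.6, and in the second because they are generalized homology groups of the finite complex $B\pi$. So Theorem 2.5 applies.

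The unbased group is the quotient of $\mathcal D(M)$ by the image of the centre of $\pi$. By Theorem 1.7 and the exact sequences above, $\mathcal D(M)$ maps to an arithmetic group with virtually polycyclic kernel. Its abelian subgroups are therefore finitely generated, and Fact 1.1(2) applies. ∎

**Example 2.8.** Both alternatives in Theorem 2.5 occur. Take $M=\mathbb{RP}^d\#\mathbb{RP}^d$ with $d$ odd. By the computation of the $L$-groups of the infinite dihedral group [CD], $\mathcal D(M)$ is of finite type for $d\equiv3\pmod4$ and is not finitely generated for $d\equiv1\pmod4$.

**Example 2.9.** Some hypothesis on higher homotopy groups is needed. Let $M$ be the boundary of a regular neighbourhood of $K=S^1\vee S^2\vee S^3$ in $\mathbb R^{d+1}$, with $d\ge7$. Since $M$ and $K$ have the same $3$-type, there is a homomorphism $\mathcal R\to\mathcal E(\widetilde K)$. It is onto, because $\mathrm{Wh}(\mathbb Z)=0$ and stable trivial thickenings are unique [Wa1]. Its target is not finitely generated [FK].

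**Example 2.10.** The restriction on the action on $\pi$ is also needed. For $n$ odd, the clutching function of $TS^{n+1}$ gives a diffeomorphism of $S^n\times S^n$ acting with infinite order on $\pi_n$. Take the product of the mapping tori for $n=3,5,7,9$, which is a bundle over $T^4$. Let $M$ be its pullback along a map from the genus two surface that is an isomorphism on $H_1$. All homotopy groups of $M$ and all $L$-groups of $\pi$ are finitely generated.

The kernels of the actions on the four groups $\pi_n(M)\otimes\mathbb Q$ are the kernels of the four coordinates $\pi\to\mathbb Z$. So self-equivalences preserve each coordinate up to sign. Every element of the Torelli group lifts to a diffeomorphism of $M$. Thus the image of the diffeomorphisms of $M$ in $\mathrm{Out}(\pi)$ contains the genus two Torelli group with finite index. It is not finitely generated [MM].

### 2.4. Arithmeticity Theorem

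Let $X$ be as in Theorem C, and put $\pi=\pi_1(X)$. Over a finite subgroup $H\le\pi$, the complex $C$ is bounded and free with finitely generated homology, so it is finitely dominated. Each $f\in\Gamma$ therefore has a Gersten torsion $\tau_H(f)\in K_1(\mathbb ZH)$.

**Theorem 2.11** (Theorem C). *The group $\ker\tau\le\Gamma$ is of finite type. If $\underline E\pi$ has a model with finitely many equivariant cells $\pi/H_i\times D^{n_i}$, then*
$$\tau(f)=\sum_i(-1)^{n_i}\operatorname{ind}_{H_i}^\pi\tau_{H_i}(f),\tag{2}$$
*and $\ker\tau$ is commensurable up to finite kernel with an arithmetic group.*

*Proof.* The first assertion follows from Propositions 1.4 and 1.8. The augmentation $C\otimes C(\underline E\pi)\to C$ is a chain equivalence intertwining $f\otimes1$ and $f$. Filter its source by the cells of $\underline E\pi$. The subquotients are $\mathbb Z\pi\otimes_{\mathbb ZH_i}C[n_i]$, so additivity gives (2).

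For the last assertion we use determinants, as [BKK] do for finite groups. Let $\mathbb K$ be a Galois number field splitting all finite subgroups of $\pi$, and let $R(H)$ be the group of virtual $\mathbb KH$-representations. Determinants give isomorphisms [Ol, Chapter 2]
$$\mathrm{Wh}(H)\otimes\mathbb Q\cong\mathrm{Hom}_{\mathrm{Gal}}\big(R(H),\mathcal O_{\mathbb K}^\times\otimes\mathbb Q\big),$$
under which induction is dual to restriction.

The category of finite subgroups and conjugation homomorphisms is equivalent to a finite category. Put $R(\pi)=\lim_HR(H)$ over this category. The functor $\mathrm{Hom}_{\mathrm{Gal}}(-,\mathcal O_{\mathbb K}^\times\otimes\mathbb Q)$ is exact, so
$$\operatorname{colim}_H\mathrm{Wh}(H)\otimes\mathbb Q\cong\mathrm{Hom}_{\mathrm{Gal}}\big(R(\pi),\mathcal O_{\mathbb K}^\times\otimes\mathbb Q\big).$$
By [LRRV, Theorem 1.1], this colimit injects into $\mathrm{Wh}(\pi)\otimes\mathbb Q$ whenever centralizers of finite cyclic subgroups have finitely generated $H_1$ and $H_2$. That condition holds when $\underline E\pi$ is cocompact.

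Define an algebraic homomorphism $\delta$ from $\Lambda_{\mathbb Q}^\times$ to the torus with character lattice $R(\pi)$ by
$$\delta(x)(\psi)=\prod_{i,k}\det\big(x\mid\mathrm{Hom}_{H_i}(\psi_{H_i},H_k(\widetilde X;\mathbb K))\big)^{(-1)^{n_i+k}}.$$
By (2) and the injectivity just quoted, $\tau(f)$ has finite order exactly when $\delta\rho(f)$ does. As $\Gamma$ is finitely generated, $\ker\tau$ and $\ker(\delta\rho)$ are commensurable. By Proposition 1.4 and Fact 1.1(3), the latter maps with finite kernel onto an arithmetic group. ∎

Formula (2) recovers Goldman's vanishing theorem [Go, Theorem A]. For infinite nilpotent $\pi$, use the model from Proposition 2.6. Every $H_i$ is then the torsion subgroup, and $\sum_i(-1)^{n_i}$ is the Euler characteristic of a nilmanifold of positive dimension, which is zero.

**Question 2.12.** Does Theorem A(1) hold if $\pi_n(M)$ is only assumed finitely generated for $2\le n\le d/2$?

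**Question 2.13.** Does the arithmeticity in Theorem C hold without the assumption on $\underline E\pi$?

## Appendix A. Arithmeticity of Equivariant Self-equivalences

We prove Theorem 1.2. The induction follows Sullivan [Su] and Goldman [Go, Appendix A]; see also Scheerer [Sc] for fibre homotopy equivalences. The models are of the kind introduced in [GHT]. Their automorphism groups are infinite-dimensional, so we construct a finite-dimensional group of automorphisms that represents every homotopy class.

Put $Q_n=\tau_{\le n}Q$, $P_n=\pi_n(Q)$ and $V_n=P_n\otimes\mathbb Q$. Let $Y_n$ be the rationalization of $Q_n$, with its $\pi$-action. Each $Q_n/\pi$ has finite skeleta. So $H^j_\pi(Q_n;P_m)$ is finitely generated, with rationalization $H^j_\pi(Y_n;V_m)$.

**Fact A.1** (see [DKS]). *Let $S_n\le\mathcal E(Q_{n-1})\times\mathrm{Aut}_\pi(P_n)$ be the stabilizer of the $k$-invariant in $H^{n+1}_\pi(Q_{n-1};P_n)$. There is an exact sequence*
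$$\pi_1\mathrm{hAut}^\pi(Q_{n-1})\to H^n_\pi(Q_{n-1};P_n)\to\mathcal E(Q_n)\to S_n\to1,$$
*in which cohomology classes act by translation in the principal fibration. It maps to the corresponding sequence for $Y_n$, whose stabilizer we denote by $S_n^{\mathbb Q}$.*

This is the homotopy sequence of the orbit map from $\mathrm{hAut}^\pi(Q_{n-1})\times\mathrm{Aut}_\pi(P_n)$ to $\mathrm{Map}^\pi(Q_{n-1},K(P_n,n+1))$, whose fibre is $\mathrm{hAut}^\pi(Q_n)$.

The map
$$\mathrm{Map}^\pi(Q_{n-1},Q_m)\to\mathrm{Map}^\pi(Q_{n-1},Y_m)\simeq\mathrm{Map}^\pi(Y_{n-1},Y_m)$$
is a rationalization of nilpotent spaces on each component. This follows by induction on $m$ from the five lemma and the preceding remark on cohomology. Consequently, if $K_n$ is the cokernel of the first map in Fact A.1, we have a map of short exact sequences
$$\begin{array}{ccccccccc}1&\to&K_n&\to&\mathcal E(Q_n)&\to&S_n&\to&1\\&&\downarrow&&\downarrow&&\downarrow\\1&\to&K_n\otimes\mathbb Q&\to&\mathcal E(Y_n)&\to&S_n^{\mathbb Q}&\to&1.\end{array}\tag{3}$$

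**Fact A.2** (Borel, Kupers; see [Go, Appendix A]). *Consider a map of short exact sequences of groups whose bottom row is algebraic with unipotent kernel. If the outer vertical maps have finite kernels and their images are arithmetic subgroups of their targets, then the same holds for the middle map.*

Write $\mathcal A(Y)$ for the rational polynomial forms on a simplicial set, and $\mathcal A^j_\bullet$ for the simplicial vector space of $j$-forms on simplices. If $\pi$ acts freely on $Y$ and $V$ is a finite-dimensional $\mathbb Q\pi$-module, then $\mathcal A^j(Y)\otimes V$ has no higher $\pi$-cohomology. Indeed, $\mathcal A^j_\bullet$ is contractible, so its normalized complex is a product of acyclic two-term complexes. By Dold–Kan, $\mathcal A^j(Y)\otimes V$ is then a product of coinduced modules.

**Proposition A.3.** *One can choose simplicial models $Y_n$, differential graded algebras*
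$$\mathcal M_n=\mathcal A(E\pi)\otimes\mathrm{Sym}(V_2^*\oplus\dots\oplus V_n^*)$$
*with diagonal $\pi$-action, and algebraic groups $\widetilde G_n$ acting $\pi$-equivariantly on both, such that:*

1. *$\mathcal M_n$ is an algebraic representation, and there is a $\pi\times\widetilde G_n$-equivariant quasi-isomorphism $\mathcal M_n\to\mathcal A(Y_n)$;*
2. *the action on $V_2\oplus\dots\oplus V_n$ is algebraic, with unipotent kernel $U_n$;*
3. *$\widetilde G_n\to\mathcal E(Y_n)$ is onto.*

*Proof.* Start with $Y_1=E\pi$ and the trivial group. Given stage $n-1$, put $\mathcal N=(\mathcal M_{n-1}\otimes V_n)^\pi$. By the acyclicity just noted, $\mathcal N$ computes $H^*_\pi(Y_{n-1};V_n)$. Choose a cocycle $\kappa\in\mathcal N^{n+1}$ representing the $k$-invariant.

Define a simplex of $Y_n$ to be a pair $(y,\omega)$, where $y$ is a simplex of $Y_{n-1}$ and $\omega$ is a $V_n$-valued polynomial $n$-form on it with $d\omega=\kappa(y)$. This is the principal fibration classified by $\kappa$, since $d$ from $\mathcal A^n_\bullet$ to the closed $(n+1)$-forms models the path fibration of $K(\mathbb Q,n+1)$.

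Define the differential of $\mathcal M_n$ by $d\omega=\kappa$, where $\omega$ now denotes the canonical element of $V_n^*\otimes V_n$. Sending it to the tautological form gives a quasi-isomorphism to $\mathcal A(Y_n)$, by the Hirsch lemma [FHT, §15].

The group $\widetilde G_{n-1}\times\mathrm{Aut}_\pi(V_n)$ acts algebraically on $\mathcal N$ by $(g,\alpha)\beta=\alpha(g^{-1})^*\beta$. Let $\widetilde S$ be the stabilizer of $[\kappa]$. The elements $\kappa-s\kappa$ for $s\in\widetilde S$ are exact and span a finite-dimensional space. So there is a finite-dimensional $\widetilde S$-invariant subspace $W\subset\mathcal N^n$ containing primitives for all of them, as well as cocycles representing all of $H^n(\mathcal N)$. Put
$$\widetilde G_n=\{(\beta,s)\in W\rtimes\widetilde S: d\beta=\kappa-s\kappa\}.$$
This is a closed subgroup. For $s=(g,\alpha)$, let $(\beta,s)$ act on $Y_n$ by
$$(y,\omega)\mapsto\big(gy,\ \alpha\omega+\beta(gy)\big),$$
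and let its pullback on $\mathcal M_n$ extend $g^*$ by $\omega\mapsto\alpha\omega+g^*\beta$. Both are well defined because $d(\alpha\omega+g^*\beta)=g^*\kappa$. The algebra $\mathcal M_n$ is generated by algebraic subrepresentations, which proves (1).

The map $\widetilde G_n\to\widetilde S$ is onto, and its kernel is the vector group of cocycles in $W$. This gives (2). That kernel acts by translations and surjects onto $K_n\otimes\mathbb Q$, while $\widetilde S$ surjects onto $S_n^{\mathbb Q}$ by induction. The bottom row of diagram (3) now gives the last assertion. ∎

*Proof of Theorem 1.2.* The kernel $N_n$ of $\widetilde G_n\to\mathcal E(Y_n)$ lies in $U_n$. By induction using (3), the elements of $\mathcal E(Y_n)$ acting trivially on all $V_m$ form a torsion-free group. Hence $N_n$ is closed under taking roots in $U_n$. By the Mal'cev correspondence it is a unipotent algebraic subgroup. Quotients by such subgroups are surjective on rational points, so $\mathcal E(Y_n)=\widetilde G_n/N_n$ is an algebraic group. By construction the bottom row of (3) is algebraic, with unipotent kernel.

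Suppose inductively that $\mathcal E(Q_{n-1})$ maps with finite kernel onto an arithmetic subgroup of $\mathcal E(Y_{n-1})$. The same holds for $\mathrm{Aut}_\pi(P_n)\to\mathrm{Aut}_\pi(V_n)$, since $\mathrm{End}_\pi(P_n)$ modulo its finite torsion ideal is an order in $\mathrm{End}_\pi(V_n)$. The stabilizer of the $k$-invariant has finite index in the stabilizer of its rationalization. So $S_n$ maps with finite kernel onto an arithmetic subgroup of $S_n^{\mathbb Q}$. Fact A.2 applied to (3) completes the induction.

Take $G_Q=\mathcal E(Y_n)$ for $n$ large. To prove assertion (1), represent $D$ by a bounded complex, and let $F_\bullet\to\mathbb Z$ be a resolution by finitely generated free $\mathbb Z\pi$-modules. Since $Q$ has finitely generated homology in each degree, integration of forms gives a $\widetilde G_n$-equivariant isomorphism
$$[C(Q),D]\otimes\mathbb Q\cong[C(Y_n),D\otimes\mathbb Q]\cong H^0\mathrm{Hom}_\pi(F_\bullet,\mathcal M_n\otimes D).$$
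In each degree the last complex is a direct sum of copies of graded pieces of $\mathcal M_n$. It is therefore an algebraic representation, and the action on its cohomology descends to $G_Q$.

Finally, by Proposition A.3(2), an element acting unipotently on all $V_m$ is unipotent in $G_Q$. A group of such elements has nilpotent image in $G_Q$ by Kolchin's theorem. That image lies in an arithmetic group, so it is polycyclic. This proves assertion (2). ∎
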